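# KAM tori for the Euler equation on the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the unforced incompressible Euler equation on the round two-sphere, rotating or not, has smooth time quasi-periodic solutions with any prescribed number of independent frequencies. They are nonlinear superpositions of Rossby–Haurwitz waves of different degrees, and they accumulate in $C^\infty$ at rigid rotation. All their particle paths are quasi-periodic. No external parameter is used.

## 1. Introduction

Let $\lambda$ be the longitude and $z=x_3$ the height on the unit sphere $\mathbb S^2$, and let $\{f,g\}=f_\lambda g_z-f_zg_\lambda$. The Euler equation on a sphere rotating with angular velocity $\Omega$ is
$$\partial_tq+\{\psi,q\}=0,\qquad q=\Delta\psi+2\Omega z. \tag{E$_\Omega$}$$
The $\beta$-plane equation is its flat approximation. If $\psi$ solves (E$_1$), $b\ne0$ and $c=b-\Omega$, then
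$$b\,\psi(bt,\lambda-ct,z)-cz \tag{1}$$
solves (E$_\Omega$). So it suffices to study (E$_1$) near rest.

In the linearization of (E$_1$), a spherical harmonic of degree $n$ and order $m$ oscillates with frequency $2m/(n(n+1))$. Waves of a single degree are exact time-periodic solutions, the Rossby–Haurwitz waves. We ask whether superpositions of different degrees persist in the nonlinear equation.

### Previous results

- **Forced equations.** Bianchini, Franzoi, Montalto and Terracina [1] constructed quasi-periodic traveling waves for the $\beta$-plane equation with a quasi-periodic force. Their long-time stability is proved in [2]. For the forced 3D Euler equation see [3].
- **Autonomous equations in two space variables.** Geng and Zhou [4] removed the force for the Charney–Hasegawa–Mima equation on $\mathbb T^2$, for most values of the deformation radius. The Euler equation has no such parameter. Feola, Montalto and Terracina [5] treated three-dimensional water waves.
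- **The unforced Euler equation in a fixed domain.** KAM theory gives quasi-periodic vortex patches [6, 7], whose vorticity is discontinuous and whose dynamics reduces to one space variable. Smooth quasi-periodic solutions on flat tori are obtained by gluing compactly supported steady vortices into regions of constant velocity [8, 9].
- **The sphere.** Steady and rigidly rotating solutions are constructed in [10, 11, 12].

To my knowledge, the following is the first KAM construction of smooth quasi-periodic solutions of the unforced Euler equation in a fixed domain. It also appears to be the first construction, by any method, of solutions with arbitrarily many frequencies on the sphere.

**Theorem 1.** Let $\nu\ge2$ and $s\ge1$ be integers. There are integers $2\le p<n_1<\dots<n_\nu$, nonzero spherical harmonics $P_i(z)e^{\mathrm ip\lambda}$ of degree $n_i$ with $P_i$ real, and $\tau>0$ with the following property.

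For every small $\varepsilon>0$ there is a compact set $\mathcal O\subset[\varepsilon,2\varepsilon]^\nu$ of relative measure $1-O(\varepsilon)$. For each $a\in\mathcal O$ there are $\omega\in\mathbb R^\nu$ and a real $\psi\in C^\infty(\mathbb T^\nu\times\mathbb S^2)$ such that:

(a) $\omega_i=\dfrac{2p}{n_i(n_i+1)}+O(\varepsilon^2)$, and $|\omega\cdot\ell|\ge(\varepsilon/|\ell|)^\tau$ for all $\ell\in\mathbb Z^\nu\setminus0$.

(b) For every $\varphi$, the function $\psi(\varphi+\omega t,\cdot)$ solves (E$_1$). The map $\varphi\mapsto\psi(\varphi,\cdot)$ is an embedding, and
$$\psi=\sum_{i=1}^\nu a_i\omega_iP_i(z)\cos(\varphi_i+p\lambda)+O(\varepsilon^2)\quad\text{in }C^s(\mathbb T^\nu\times\mathbb S^2).$$

(c) The particle flow is $X(\varphi+\omega t)\circ X(\varphi)^{-1}$ for a smooth family $X(\varphi)$ of area-preserving diffeomorphisms. Moreover $q=Q\circ X^{-1}$, where $Q=Q(z)$ and $Q'>0$.

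(d) The linearized equation on $p$-fold symmetric isovortical perturbations is reducible to constant coefficients. Its solutions grow at most linearly, in the norm given in §7.

**Corollary 2.** Let $c+\Omega\ne0$ and $\nu\ge2$. Every $C^\infty$ neighborhood of the rigid rotation $\psi=-cz$ contains an embedded $\nu$-torus that is invariant under (E$_\Omega$) and carries a linear flow with rationally independent frequencies. This includes the non-rotating case $\Omega=0$.

The modes $(p,n_i)$ are specially chosen. We make no claim for arbitrary finite sets of modes.

### Method

There are three obstacles.

1. Waves induce a zonal drift with shear, and shear produces resonances on a dense set of latitudes. We work in Lagrangian coordinates and use the whole vorticity profile $Q$ as a counterterm that cancels the drift.
2. All linear frequencies are rational, and there is no external parameter. We take the $n_i$ to be primes at bounded distance from $p$, which the Maynard–Tao theorem allows. This excludes the resonances that the amplitudes cannot detune.
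3. The equation is quasi-linear. We reduce the linearized operator only on $L^2$, in a Schatten class, and recover spatial regularity by ellipticity.

Several ideas are borrowed. The traveling-wave symmetry is used as in [1]. Counterterms go back to Moser [13], and amplitudes are used as parameters as in [14]. We treat the tangential directions by differentiating along the torus, as in [15], and use shrinking complex parameter domains, as in [16]. Transport coordinates are also retained along the iteration in [4].

**Constants.** We choose, in order: a large integer $M=M(\nu,s)$; the offsets $\kappa_i=n_i-p$; two constants $L,\eta$; a large $p$; a small $\varepsilon$. The constants $C_*,c_*$, and those in asymptotics as $p\to\infty$, are independent of $p$. Other constants may depend on $p$, but not on $\varepsilon$ or on the step of the iteration.

## 2. Setting

### 2.1 Norms

Write $|\ell|=\sum|\ell_i|$, $r(\ell)=\sum\ell_i$, $N(n)=n(n+1)$ and $\Lambda=(-\Delta)^{1/2}$. The sphere has total measure one. The spaces $H^{\pm1}$ consist of functions of mean zero, with norms $\|\Lambda^{\pm1}f\|_{L^2}$.

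For $u=\sum u_\ell e^{\mathrm i\ell\cdot\varphi}$ with values in a Banach space $\mathcal B$, put $\langle u\rangle=u_0$ and $|u|_{\sigma,\mathcal B}=\sum e^{\sigma|\ell|}\|u_\ell\|_{\mathcal B}$. We omit $\mathcal B$ when it is $L^2$. For a function on $\mathbb T^\nu\times\mathbb S^2$, let $f_{\ell,n}$ be the component of $f_\ell$ of degree $n$, and put
$$\|f\|_{\sigma,\rho,b}=\sum_{\ell,n}e^{\sigma|\ell|+\rho n}(1+n)^b\sqrt{2n+1}\,\|f_{\ell,n}\|_{L^2},\qquad b\ge0 .$$

These are algebra norms. Indeed, a harmonic $f$ of degree $n$ is a matrix coefficient $(u,\pi_n(\cdot)e)$ of the irreducible representation $\pi_n$ of $SO(3)$, where $e$ is the unit zonal vector and $\|u\|=\sqrt{2n+1}\|f\|_{L^2}$. Decompose $\pi_n\otimes\pi_{n'}$ into irreducibles, which have degree at most $n+n'$, and apply Cauchy–Schwarz.

The rotation generators $V_\alpha=\{x_\alpha,\cdot\}$ have norm $n$ in degree $n$, and $\{f,g\}=x\cdot(Vf\times Vg)$. With $\operatorname{ad}h=\{h,\cdot\}$, the usual Cauchy estimates therefore give, for $\rho\le1$,
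$$\|(\operatorname{ad}h)^kf/k!\|_{\sigma,\rho/2,0}\le\big(C\rho^{-2}\|h\|_{\sigma,\rho,0}\big)^k\|f\|_{\sigma,\rho,0}. \tag{2}$$

For zonal $Q=Q(z)$ we have $\|Q'\|_{\sigma,\rho,0}\le\|Q\|_{\sigma,\rho,2}$. This holds because the derivative of the $n$th Legendre polynomial is a nonnegative combination of lower ones, with coefficients summing to $N(n)/2$.

### 2.2 Lagrangian formulation

A function is *traveling* if $\partial_\lambda f_\ell=\mathrm ip\,r(\ell)f_\ell$ for all $\ell$. Then $\langle f\rangle$ is zonal. *Even* and *odd* refer to $(\varphi,\lambda)\mapsto(-\varphi,-\lambda)$. Write $\partial_i=\partial_{\varphi_i}$.

A *configuration* is a pair $X=(X_1,X_2,X_3)$, $A=(A_1,\dots,A_\nu)$ obtained from $(x,0)$ by finitely many substitutions
$$X^+=e^{\operatorname{ad}h}X,\qquad A_i^+=e^{\operatorname{ad}h}A_i+\int_0^1e^{t\operatorname{ad}h}\partial_ih\,dt, \tag{3}$$
where $h$ is odd, traveling and of mean zero on $\mathbb S^2$. The $A_i$ are even, traveling and of mean zero. For real $h$, each $X(\varphi)$ is an area-preserving diffeomorphism. We have
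$$\partial_iX=\{A_i,X\},\qquad \partial_iA_k-\partial_kA_i=\{A_i,A_k\}. \tag{4}$$
The first identity is preserved by (3), by Duhamel's formula. In the second, the difference of the two sides has mean zero and Poisson-commutes with $X$, so it vanishes. Identities extend to complex parameters by analytic continuation.

Let $\Delta_X=\sum_\alpha(\operatorname{ad}X_\alpha)^2$ be the Laplacian pulled back by $X$. It preserves parity and traveling functions. Given $\omega$ and a zonal $Q$ of mean zero, set $D=\omega\cdot\partial_\varphi$ and
$$E=\Delta_X(\omega\cdot A)+2X_3-Q .$$

Suppose $E=0$, and put $\psi=(\omega\cdot A)\circ X^{-1}$. By (4), the curves $X(\varphi+\omega t)(x)$ are the particle paths of $\psi(\varphi+\omega t)$. The function $\Delta\psi+2z=Q\circ X^{-1}$ is constant along them. Thus $\psi$ solves (E$_1$), and our task is to solve $E=0$.

If we apply (3) and add $\dot\omega,\dot Q$ to $\omega,Q$, then, with $D^+=(\omega+\dot\omega)\cdot\partial_\varphi$,
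$$E^+=e^{\operatorname{ad}h}\Big[E+Q+\Delta_X\Big(\dot\omega\cdot A+\int_0^1e^{-t\operatorname{ad}h}D^+h\,dt\Big)\Big]-Q-\dot Q. \tag{5}$$
Up to terms quadratic in $(E,h,\dot\omega)$, this equals
$$E+\Delta_X(Dh+\dot\omega\cdot A)+Q'\partial_\lambda h-\dot Q. \tag{6}$$
Applying the derivation $\partial_i-\operatorname{ad}A_i$ to $E$ and using (4) gives
$$\Delta_XDA_i+Q'\partial_\lambda A_i=\partial_iE-\{A_i,E\}. \tag{7}$$

### 2.3 The linearized operator

A *mode* is a pair $j=(m,n)$ with $m\in p\mathbb Z\setminus0$ and $n\ge|m|$. Its frequency is $\mu_j=2m/N(n)$, so $|\mu_j|\le2/(n+1)$. Let $\mathcal H\subset L^2$ be spanned by the corresponding harmonics, and grade it by the order: $\mathcal H=\bigoplus\mathcal H_m$. Let $\mathfrak S$ be the Schatten class of exponent 3 on $\mathcal H$.

For $(X,Q)$ near $(x,2z)$, define
$$G=(-\Delta_X)^{-1}:H^{-1}\to H^1,\qquad S=(Q')^{1/2}|\partial_\lambda|^{1/2},\qquad J=\operatorname{sign}m,\qquad B=SGSJ .$$
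The operator $G$ is given by a Neumann series. The operator $S$ kills zonal functions, and $Q'\partial_\lambda=\mathrm iSJS$.

Since $|\partial_\lambda|^{1/2}\Lambda^{-1}$ lies in the Schatten class of exponent 6, we have $B\in\mathfrak S$. In the norm $|\cdot|_{\sigma,\mathfrak S}$, it depends holomorphically on $(X,Q)$ measured in $\|\cdot\|_{\sigma,0,2}$. At $(x,2z)$ it equals $B^0=\operatorname{diag}\mu_j$. Applying $-SG$ to (7) gives
$$(D-\mathrm iB)SA_i=-SG(\partial_iE-\{A_i,E\}). \tag{8}$$

An operator function $R(\varphi)$ is *admissible* if:

- $R_\ell\mathcal H_m\subset\mathcal H_{m+pr(\ell)}$;
- $JR(\varphi)$ is self-adjoint for real $\varphi$ and real parameters;
- $R$ exchanges even and odd functions.

A *generator* $Y$ has the first two properties and preserves parity. The operator $B$ is admissible. Conjugating $D-\mathrm iB$ by $U=e^{\mathrm iY}$ replaces $B$ by the admissible operator $U^{-1}BU+\mathrm iU^{-1}(DU)$.

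We use the following bound of Bhatia, Davis and McIntosh [17].

**(S)** Let $Z=\bigoplus Z_m$ be compact and self-adjoint, and let $\theta\in\mathbb R$. Suppose $|\theta+\mu-\mu'|\ge\gamma$ for all $m$, all $\mu\in\operatorname{spec}Z_m$ and all $\mu'\in\operatorname{spec}Z_{m+pr}$. Then, on operators that shift the grading by $pr$, the map $\theta-[Z,\cdot]$ has an inverse of norm at most $C_*/\gamma$. This holds both in operator norm and in $\mathfrak S$.

To see this, take $g\in L^1(\mathbb R)$ with $\int g(t)e^{\mathrm itx}dt=1/x$ for $|x|\ge1$. The inverse is $\gamma^{-1}\int g(t)e^{\mathrm it(\theta-[Z,\cdot])/\gamma}dt$, and the exponentials are isometries.

## 3. Choice of the modes

Let $\mathsf h_\kappa$ be the normalized Hermite functions on $\mathbb R$. For a finite set $I$ of nonnegative integers, let $W_I$ be the matrix with zero diagonal and off-diagonal entries $w(\kappa,\kappa')=\int\mathsf h_\kappa^2\mathsf h_{\kappa'}^2$.

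**Lemma 3.** There is a set $I=\{\kappa_1<\dots<\kappa_\nu\}$ of positive even integers such that:

1. $W=W_I$ is invertible;
2. $\sum\ell_i\kappa_i\ne0$ for $0<|\ell|\le M$;
3. for infinitely many integers $p$, all the numbers $p+\kappa_i$ are prime.

*Proof.* Mehler's formula gives
$$\sum w(\kappa,\kappa')u^\kappa v^{\kappa'}=[2\pi(1-u)(1-v)(1-uv)]^{-1/2}.$$
With $c_t=4^{-t}\binom{2t}t$, it follows that $\sqrt{2\pi}\,w(\kappa,\kappa')=\sum_tc_tc_{\kappa-t}c_{\kappa'-t}$. Since $\sum_tc_tc_{\kappa-t}=1$, we get $\sqrt{2\pi}\,w(\kappa,\kappa')\sim c_{\kappa'}\to0$ as $\kappa'\to\infty$ with $\kappa$ fixed.

Call $I$ *good* if $W_I$ is invertible and $\varsigma_I=\mathbf 1^TW_I^{-1}\mathbf 1\ne0$. Every pair is good. Adjoin a large $\kappa'$ to a good set $I$. The new column is $w=c(\mathbf 1+o(1))$ with $c\to0^+$. Hence $w^TW_I^{-1}w=c^2(\varsigma_I+o(1))\neq0$, and the enlarged matrix is invertible. The new value of $\varsigma$ is
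$$\varsigma_I-\frac{(1-\mathbf 1^TW_I^{-1}w)^2}{w^TW_I^{-1}w},$$
which tends to infinity in modulus. So the enlarged set is good.

The Maynard–Tao theorem [18, §4] provides $K=K(\nu)$ with the following property. If a set of $K$ integers misses a residue class modulo every prime, then infinitely many of its translates contain at least $\nu$ primes.

Choose successively $K$ positive multiples of $K!$, each more than $M$ times the previous one, so that every subset with at least two elements is good. The theorem applies to this set. By pigeonhole, a fixed subset of $\nu$ elements has property 3. ∎

From now on $p$ is one of these integers. Put $n_i=p+\kappa_i$, $N_i=N(n_i)$ and $\omega_i^0=2p/N_i$. The modes $(\pm p,n_i)$ are *tangential*, and for them we set $\ell(j)=\pm e_i$. For all other modes set $\ell(j)=0$.

In the next lemma we also allow $m=0$ and $n=\infty$, with $\mu_j=0$ and $\ell(j)=0$. Consider triples $(\ell,j,j')$ with $m'=m+pr(\ell)$. Such a triple is *resonant* if $\omega^0\cdot\ell=\mu_{j'}-\mu_j$, and *trivial* if $\ell=\ell(j')-\ell(j)$.

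**Lemma 4.** Fix $L>M$ and $\eta>0$, and let $p$ be large. For $0<|\ell|\le L$ we have $\omega^0\cdot\ell\ne0$, and a resonant triple is trivial in each of these cases:

(a) $r(\ell)\ne0$;

(b) $\max(|\mu_j|,|\mu_{j'}|)\ge\eta/p$;

(c) $|\ell|\le M$, the degrees $n,n'$ are finite, and $|n-n'|\le Mn_\nu$.

*Proof.* The rational functions $1/N(x+\kappa)$, $\kappa\ge0$, are linearly independent, as one sees from the leftmost pole. So, for large $p$, there is no nonzero relation among the numbers $1/N(p+\kappa)$ with bounded $\kappa$ and bounded integer coefficients. In particular $\omega^0\cdot\ell\neq0$.

*Case $r=r(\ell)\ne0$.* By symmetry take $r>0$. We have $p\,\omega^0\cdot\ell/2=r+O(1/p)$. Also $p|\mu_j|/2<1$ always, and $p|\mu_j|/2<1/2$ if $|m|\ge2p$. Hence $r\le2$.

If $r=2$, then $m'=p$, $m=-p$ and $n,n'=p+O(1)$. If $r=1$, then $\mu_j$ and $\mu_{j'}$ do not have opposite signs. So one of the orders is $0$, the other is $\pm p$, and the latter mode has degree $p+O(1)$. In both cases linear independence shows that the triple is trivial.

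*Case $r=0$.* Now $m=m'\ne0$, and by symmetry $m=wp$ with $w\ge1$. We first show that
$$n,n'\le p^{5/3}. \tag{9}$$
In case (b), $\omega^0\cdot\ell=O(p^{-2})$, so both frequencies exceed $\eta/(2p)$ and $n,n'\le4p/\eta$. In case (c), Lemma 3(2) gives $|\omega^0\cdot\ell|\ge p^{-2}$, while $|\mu_j-\mu_{j'}|\le4Mn_\nu/\min(n,n')^2$. Hence $n,n'=O(p^{3/2})$. This proves (9), and so $w\le p^{2/3}$.

With $N=N(n)$ and $N'=N(n')$, the resonance reads
$$\sum_i\frac{\ell_i}{N_i}=\frac w{N'}-\frac wN. \tag{10}$$
If $\ell_i\ne0$, the prime $n_i$ divides the denominator of the left side. So it divides $NN'$.

At most one of the primes $n_1,\dots,n_\nu$ divides $N$. By (9), two of them cannot divide the same factor $n$ or $n+1$. If $n=\alpha n_i$ and $n+1=\alpha'n_k$, then $(\alpha'-\alpha)p=O(p^{2/3})$. This forces $\alpha=\alpha'$ and $\alpha(\kappa_k-\kappa_i)=1$, which is impossible by parity. The same holds for $N'$.

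Consequently $\ell=l(e_i-e_k)$, where $n_i$ divides only $N'$ and $n_k$ divides only $N$. Write $n'+u'=\alpha'n_i$ and $n+u=\alpha n_k$ with $u,u'\in\{0,1\}$. Multiplying (10) by $n_i$ and reducing modulo $n_i$ gives $w\equiv(-1)^{u'}l\alpha'$. Both sides are $O(p^{2/3})$, so they are equal. Likewise $w=(-1)^ul\alpha$. Since $wp\le n'\le\alpha'n_i$, we get $|l|=1$ and $\alpha=\alpha'=w$.

If $l=-1$, then $n'=wn_i-1$ and $n=wn_k-1$, so the two sides of (10) have opposite signs. Hence $l=1$, $n'=wn_i$ and $n=wn_k$. Now (10) reduces to
$$(n_i+1)(n_k+1)=(n_i+1/w)(n_k+1/w).$$
Thus $w=1$ and the triple is trivial. ∎

Taking $m=0$ in the lemma gives, for $0<|\ell|\le L$,
$$\omega^0\cdot\ell=\mu_{(pr(\ell),n)}\quad\text{only if }\ell=\pm e_i\text{ and }n=n_i\text{ for some }i. \tag{11}$$

The function $P_i$ is a multiple of $(1-z^2)^{p/2}C^{(p+1/2)}_{\kappa_i}(z)$. By the classical limit from Gegenbauer to Hermite polynomials, we can normalize it so that
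$$p^2P_i(y/\sqrt p)\to\mathsf h_{\kappa_i}(y)\qquad(p\to\infty). \tag{12}$$
The left side and its first four derivatives are bounded by $C_*e^{-y^2/4}$ for $|y|\le\sqrt p$. Thus $P_i=O(p^{-2})$, and each $z$-derivative costs a factor $p^{1/2}$.

## 4. Normal form of order $M$

Put $\zeta_i^\pm=a_ie^{\pm\mathrm i\varphi_i}$ and $\xi_i=a_i^2=\zeta_i^+\zeta_i^-$. Call a Banach-valued function *regular* if it is holomorphic in $\zeta$ near $0\in\mathbb C^{2\nu}$. A superscript $(d)$ denotes the Taylor part of degree $d$. That part contains only harmonics $|\ell|\le d$.

### 4.1 The approximate solution

Apply (3) once to $(x,0)$, with
$$h=\sum_{d=1}^Mh^{(d)},\qquad h^{(1)}=\sum_ia_iP_i\sin(\varphi_i+p\lambda),\qquad\langle h\rangle=0 .$$
We seek $Q=2z+\cdots$ and $\omega=\omega^0+\cdots$ as polynomials in $\xi$. With $\psi=e^{-\operatorname{ad}h}(\omega\cdot A)=Dh-\frac12\{h,Dh\}+\cdots$, we have
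$$e^{-\operatorname{ad}h}E=\Delta\psi+2z-e^{-\operatorname{ad}h}Q. \tag{13}$$

Let $\mathcal E=\Delta\,\omega^0\cdot\partial_\varphi+2\partial_\lambda$. The degree one part of (13) is $\mathcal Eh^{(1)}=0$. For $2\le d\le M$, the degree $d$ part is
$$\mathcal Eh^{(d)}+\omega^{(d-1)}\cdot\partial_\varphi\Delta h^{(1)}-Q^{(d)}+F_d .$$
Here $F_d$ is determined by earlier terms. By induction it is real, even, traveling, of mean zero, and of spherical degree at most $dn_\nu$.

By (11), $h^{(d)}$ can cancel every component of $F_d$ except two kinds. The component $\ell=0$ is zonal, and $Q^{(d)}$ cancels it. The components $(\ell,n)=(\pm e_i,n_i)$ add up to $c_i(\xi)a_iP_i\cos(\varphi_i+p\lambda)$ for a polynomial $c_i$, and $\omega_i^{(d-1)}$ cancels them.

By (2), the resulting $X,A,E,G,B$ are regular, and $E=O(|\zeta|^{M+1})$. Since $\langle\{h^{(1)},\partial_kh^{(1)}\}\rangle=p\,\xi_kP_kP_k'$, the averages in degree two are
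$$\langle\psi^{(2)}\rangle=-\frac p2\sum_k\xi_k\omega_k^0P_kP_k',\qquad Q^{(2)}=-p\sum_k\xi_k\Big(\frac{\omega_k^0}2\Delta+p\Big)(P_kP_k'). \tag{14}$$

**Lemma 5 (twist).** Write $\omega^{(2)}=\mathsf A\xi$. Then $2p\,\mathsf A\to W$ as $p\to\infty$.

*Proof.* The operator $D+\operatorname{ad}\psi$ annihilates $e^{-\operatorname{ad}h}Q$. So (13) gives
$$D\Delta\psi+2\partial_\lambda\psi+\{\psi,\Delta\psi\}=O(|\zeta|^{M+1}). \tag{15}$$
Let $f_i=P_ie^{\mathrm i(\varphi_i+p\lambda)}$ and $b_i=pa_i/N_i$, so that $\psi^{(1)}=\sum b_i(f_i+\bar f_i)$. For $i\ne k$, the parts $\chi^\mp$ of $\psi^{(2)}$ with harmonics $e_i\mp e_k$ satisfy
$$\mathcal E\chi^-=b_ib_k(N_k-N_i)\{f_i,\bar f_k\},\qquad\mathcal E\chi^+=b_ib_k(N_k-N_i)\{f_i,f_k\}.$$

Multiply the cubic part of (15) by $\bar f_i$ and integrate over $\mathbb T^\nu\times\mathbb S^2$ with normalized measure. Using $\{f_k,\Delta\chi\}+\{\chi,\Delta f_k\}=\{f_k,(\Delta+N_k)\chi\}$, we obtain
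$$\mathrm ipa_i\,\omega_i^{(2)}\int P_i^2=\sum_kb_k\int\{\bar f_i,f_k+\bar f_k\}\,(\Delta+N_k)\psi^{(2)} .$$
There are three kinds of contribution to $\omega_i^{(2)}$. We estimate them using (12).

*Differences.* We have $\{f_i,\bar f_k\}=\mathrm ip(P_iP_k)'e^{\mathrm i(\varphi_i-\varphi_k)}$. Hence
$$(1-z^2)\partial_z\chi^-=\tfrac12p^2a_ia_kP_iP_ke^{\mathrm i(\varphi_i-\varphi_k)}.$$
After an integration by parts, the contribution of $k\ne i$ is
$$\frac{p^3\xi_k}{2\int P_i^2}\Big[\int\frac{P_i^2P_k^2}{1-z^2}-\frac1{N_k}\int\big((P_iP_k)'\big)^2\Big]=\frac{\xi_k}{2p}\big(w(\kappa_i,\kappa_k)+o(1)\big).$$

*Sums.* On the harmonic $e_i+e_k$, the operator $\mathcal E$ has symbol $-\mathrm i(N(\omega_i^0+\omega_k^0)-4p)$ with $N\ge4p^2$. Its modulus is at least $N/p$, so $\|(\Delta+N_k)\mathcal E^{-1}\|=O(p)$ there. Also $N_k-N_i=O(p)$ and $\|\{f_i,f_k\}\|^2/\|f_i\|^2=O(p^{-1})$. The contribution is $O(p^{-3}|\xi|)$.

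*The mean, $k=i$.* By (14), $(\Delta+N_i)\langle\psi^{(2)}\rangle=O(p^{-3/2}|\xi|)$ uniformly. Also $\int|(P_i^2)'|\big/\int P_i^2=O(p^{1/2})$. The contribution is $O(p^{-2}|\xi|)$. ∎

### 4.2 Reduction of $B$

The entries of $B^{(d)}$ are indexed by triples $(\ell,j,j')$ with $|\ell|\le d$ and $|n-n'|\le dn_\nu$. The second restriction follows from $\Delta_X=e^{\operatorname{ad}h}\Delta e^{-\operatorname{ad}h}$ and the degree bounds on $h$ and $Q$. Both restrictions are stable under products.

For $d\le M$, the divisors $\omega^0\cdot\ell+\mu_j-\mu_{j'}$ of the nontrivial triples in this range are bounded away from zero:

- For $\ell\ne0$ they are nonzero by Lemma 4(c), and they tend to $\omega^0\cdot\ell\ne0$ as $n\to\infty$.
- For $\ell=0$ there are only finitely many nontrivial triples, and they have $m=m'$ and $n\ne n'$.

Division by these divisors preserves $\mathfrak S$, since each operator is a finite sum of weighted shifts $n\mapsto n+\text{const}$.

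We may therefore conjugate successively by $e^{\mathrm iY^{(d)}}$, $d=1,\dots,M$, with generators in $\mathfrak S$, and remove all nontrivial entries of degree at most $M$. Then conjugate by $\Theta=\operatorname{diag}e^{\mathrm i\ell(j)\cdot\varphi}$. This makes the trivial entries independent of $\varphi$.

**From now on we change the grading.** The space $\mathcal H_0$ is the span of the $2\nu$ tangential modes, and these modes are removed from $\mathcal H_{\pm p}$. We have obtained
$$U^{-1}(D-\mathrm iB)U=D-\mathrm i(Z+R), \tag{16}$$
with the following properties:

- $U\Theta^{-1}-I$ is regular, $\mathfrak S$-valued, and vanishes at $\zeta=0$.
- $U^{-1}$ preserves parity. It identifies traveling $\mathcal H$-valued functions with functions $g$ such that $g_\ell\in\mathcal H_{pr(\ell)}$.
- $Z$ and $R$ are admissible for the new grading, and $|R|_{2,\mathfrak S}=O(|a|^{M+1})$.
- $Z=\bigoplus Z_m$ is independent of $\varphi$ and polynomial in $a$.

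Moreover $Z=Z^0+O(|a|^2)$, where $Z^0$ is zero on $\mathcal H_0$ and equals $\operatorname{diag}\mu_j$ elsewhere. There is no linear term because there is no trivial entry with $|\ell|=1$.

**Lemma 6.** For $m\ne0$ we have $Z_m=Z_m^0+\sum_i\xi_iZ_{m,i}+O(|a|^3)$, uniformly in $m$, and
$$|(Z_{m,i}f,f)|\le C_*\|f\|\,\|\Lambda^{-1}f\|\le C_*p^{-1/2}\|f\|\,(|Z_m^0|f,f)^{1/2}.$$

*Proof.* All bounds below refer to the coefficients of the monomials in $\zeta$.

By (12) and Bernstein's inequality, the Hamiltonian fields $v$ of the coefficients of $h^{(1)}$ satisfy $\|\nabla^tv\|_\infty\le C_*p^{t-1}$ for $t=0,1,2$. The form of $-\Delta_X$ is the Dirichlet form of the pulled-back metric, and the area form is unchanged. So $\Delta_X^{(1)}$ and $\langle\Delta_X^{(2)}\rangle$ are given by first and second Lie derivatives of the inverse metric along these fields. The term $h^{(2)}$ does not contribute, since $\langle h^{(2)}\rangle=0$. These Lie derivatives are bounded by $C_*$. Hence
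$$\|\Lambda G^{(1)}\Lambda\|+\|\Lambda\langle G^{(2)}\rangle\Lambda\|\le C_* .$$
By (12) and (14), the function $g=\partial_zQ^{(2)}$ is also bounded by $C_*$. Now
$$B^{(1)}=2|\partial_\lambda|^{1/2}G^{(1)}|\partial_\lambda|^{1/2}J,\qquad\langle B^{(2)}\rangle=|\partial_\lambda|\big(2\langle G^{(2)}\rangle+\tfrac12g\Lambda^{-2}+\tfrac12\Lambda^{-2}g\big)J .$$
Since $|\partial_\lambda|\le\Lambda$, the operator $\langle B^{(2)}\rangle$ satisfies the required form bound. The operator $B^{(1)}$ connects orders whose ratio is between $1/2$ and $2$, so $\|B^{(1)}\Lambda\|\le C_*$.

If $m'=m+p$ and both orders are nonzero, then $\mu_{j'}-\mu_j<1/p$. So the divisors defining $Y^{(1)}$ have modulus at least $1/(2p)$. As $\Lambda$ commutes with $B^0$, (S) gives $\|Y^{(1)}\Lambda\|\le C_*p$. Because $\Lambda\ge p$ on $\mathcal H$, it follows that $\|[B^{(1)},Y^{(1)}]\Lambda\|\le C_*$.

The quadratic part of $Z_m$ is the compression to $\mathcal H_m$ of $\langle B^{(2)}+\frac{\mathrm i}2[B^{(1)},Y^{(1)}]\rangle$, which is linear in $\xi$. This proves the first inequality. The second follows from $|Z_m^0|\ge2p\Lambda^{-2}$. ∎

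## 5. The iteration

Set $\tau=(\nu+3)(\nu+4)^2$ and
$$\Gamma_k=2^k/\varepsilon,\quad\delta_k=\varepsilon^{M(3/2)^k},\quad\sigma_k=1+\tfrac1{k+1},\quad\rho_k=\Gamma_k^{-\tau-2},\quad d_k=\delta_k^{1/10}.$$

At step $k$ we write $\alpha\preceq\alpha'$ if $\alpha\le\Gamma_k^{C_0}\alpha'$, where **$C_0$ depends only on $\nu$**. Multiplicative constants depending on $p$ or $M$ are absorbed in one factor $\Gamma_k$ by taking $\varepsilon$ small. Only finitely many exponents $C_0$ occur. We choose $M$ so large that all the factors $\Gamma_k^{C_0}$ are at most $\delta_k^{-1/100}$, and that $M\ge10(s+1)(\tau+2)$.

We construct decreasing compact sets $\mathcal O_k$, starting from $\mathcal O_0=[\varepsilon,2\varepsilon]^\nu$. On the complex $d_k$-neighborhood $\mathcal D_k$ of $\mathcal O_k$ we construct a *state* $(X,A,Q,\omega,U,Z,R)$, holomorphic in $a$, with these properties:

- $(X,A)$ is a configuration, $Q$ is zonal of mean zero, and $X,A,Q,\omega$ are real for real $a$.
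- $U$ is the initial $U$ multiplied on the right by factors $e^{\mathrm iY}$, where each $Y$ is a generator.
- (16) holds, with $Z$ constant and $Z,R$ admissible.
- **(I$_k$)** $\|E\|_{\sigma_k,\rho_k,0}\le\delta_k$ and $|R|_{\sigma_k,\mathfrak S}\le\delta_k$.
- **(II$_k$)** For $k\ge1$, the state differs from the previous one by at most $\delta_{k-1}^{3/4}$. Here $X,A,Q$ are measured in $\|\cdot\|_{\sigma_k,\rho_k,2}$, $\omega$ in $\mathbb C^\nu$, and $U^{\pm1},Z$ in $|\cdot|_{\sigma_k,\mathfrak S}$.

Section 4 provides state 0. By (II), every state is within $O(\varepsilon^{M/2})$ of state 0. In particular, $X-x$, $A$, $Q-2z$ and $U-\Theta$ are $O(\varepsilon)$, while $\omega-\omega^0$ and $Z-Z^0$ are $O(\varepsilon^2)$.

For real $a$ and $m\ne0$, the block $Z_m$ is self-adjoint, because $J=\pm1$ on $\mathcal H_m$. Let $\Sigma_m$ be its spectrum, which contains $0$. Put $\Sigma_0=\{0\}$.

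Given state $k$, let $\mathcal O_{k+1}$ be the set of $a\in\mathcal O_k$ such that
$$|\omega\cdot\ell+\mu-\mu'|\ge2(\varepsilon/|\ell|)^\tau\qquad\text{for all }m,\ \mu\in\Sigma_m,\ \mu'\in\Sigma_{m+pr(\ell)}, \tag{17}$$
whenever $\Gamma_{k-1}<|\ell|\le\Gamma_k$. Here $\Gamma_{-1}=0$.

The divisors controlled at an earlier step $k'$ have since moved by at most $C\Gamma_{k'}\delta_{k'}^{3/4}\le(\varepsilon/\Gamma_{k'})^\tau$. So on $\mathcal O_{k+1}$, state $k$ satisfies (17) without the factor 2 for all $0<|\ell|\le\Gamma_k$.

We now construct state $k+1$, dropping the index $k$. Let $\sigma'$ be the midpoint of $\sigma_{k+1}$ and $\sigma$. Let $\Pi$ retain the harmonics $0<|\ell|\le\Gamma$. Since $e^{-\Gamma(\sigma-\sigma')}\le\delta$, the harmonics $|\ell|>\Gamma$ gain a factor $\delta$ whenever the strip shrinks by $\sigma-\sigma'$.

### Step 1. Small divisors

Let $v_i=U^{-1}SA_i$. Then $\langle v_i\rangle$ is an even element of $\mathcal H_0$, and
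$$\langle v_i\rangle=\sqrt{2p}\,a_iP_i\cos p\lambda+O(\varepsilon^2). \tag{18}$$
Thus the vectors $\varepsilon^{-1}\langle v_i\rangle$ form a uniformly well-conditioned basis of the even subspace of $\mathcal H_0$.

Apply $U^{-1}$ to (8), use (16), and average. This gives $\|Z_0\langle v_i\rangle\|\preceq\delta$. Let $T$ equal $Z_0$ on the odd subspace of $\mathcal H_0$ and zero on its orthogonal complement. Since $Z_0$ exchanges parity, $T^2=0$ and $\|Z_0-T\|\preceq\delta$.

Fix $a_*\in\mathcal O_{k+1}$, and let $Z'$ be $Z(a_*)$ with its block on $\mathcal H_0$ replaced by zero. By (S), $\omega\cdot\ell-[Z',\cdot]$ has an inverse of norm at most $C(|\ell|/\varepsilon)^\tau$ on operators that shift the grading by $pr(\ell)$. It commutes with $[T,\cdot]$, whose cube is zero. So $\omega\cdot\ell-[Z'+T,\cdot]$ has an inverse of norm at most $C(|\ell|/\varepsilon)^{3\tau}$.

For $|a-a_*|<d_{k+1}$, Cauchy's estimate shows that $Z$ and $\omega$ move by at most $Cd_{k+1}/d_k=C\delta^{1/20}$. A Neumann series then gives the first bound below, on $\mathcal D_{k+1}$ and for $0<|\ell|\le\Gamma$. The other two follow in the same way:
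$$\|(\omega\cdot\ell-[Z,\cdot])^{-1}\|,\ \ \|(\omega\cdot\ell-Z_{pr(\ell)})^{-1}\|\le C(|\ell|/\varepsilon)^{3\tau},\qquad|\omega\cdot\ell|^{-1}\le C\Gamma^{2\tau}. \tag{19}$$
For $0<|\ell|\le M+1$, the second inverse is $O(1)$. This follows from (11) and $Z-Z^0=O(\varepsilon^2)$.

### Step 2. Solving the linear equation in low regularity

Let $f$ be even, traveling and $\mathcal H$-valued. By (18) there is a unique $\beta(f)\in\mathbb C^\nu$ such that $g=U^{-1}f-\beta(f)\cdot v$ has average zero. Put
$$\mathcal Vf=U(D-\mathrm iZ)^{-1}\Pi g .$$
This function is odd and traveling. By (16), (19) and (I$_k$),
$$|\mathcal Vf|_\sigma+|\beta(f)|\preceq|f|_\sigma,\qquad|(D-\mathrm iB)\mathcal Vf+\beta(f)\cdot SA-f|_{\sigma'}\preceq\delta|f|_\sigma. \tag{20}$$
For an even traveling $H^{-1}$-valued function $w$, define the even $H^1$-valued function
$$F[w]=G\big(w+\mathrm iSJ\,\mathcal VSGw\big)-\beta(SGw)\cdot A .$$

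**Claim.** On zonal $w$ independent of $\varphi$, the map $w\mapsto\langle F[w]\rangle$ equals $(-\Delta)^{-1}+O(\varepsilon)$ as an operator $H^{-1}\to H^1$.

Take $\|w\|_{H^{-1}}=1$ and put $f=SGw$. Since $S$ kills $(-\Delta)^{-1}w$, we have $|f|_1=O(\varepsilon)$. Hence $\beta(f)=O(1)$ and $|g|_1=O(\varepsilon)$.

In state 0, the functions $\Theta U^{-1}SG$ and $\Theta v_i$ are regular. So in the present state the part of $g$ with $|\ell|>M+1$ is $O(\varepsilon^{M/2})$ in $|\cdot|_1$. Step 1 now gives
$$|\mathcal Vf|_0\le C\varepsilon+C\varepsilon^{M/2-3\tau}=O(\varepsilon).$$
Since $A$ and $G-(-\Delta)^{-1}$ are also $O(\varepsilon)$, the claim follows.

By the claim there is a zonal $w_0$ with $\|w_0\|_{H^{-1}}\preceq\delta$ such that $F=F[E-w_0]$ has average zero. Put
$$u=\mathcal VSG(E-w_0),\qquad\dot\omega=\beta(SG(E-w_0)).$$
Then $|F|_{\sigma,H^1}+|u|_\sigma+|\dot\omega|\preceq\delta$, and (20) says that $|SF-Du|_{\sigma'}\preceq\delta^2$.

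A traveling $\mathcal H$-valued function has average zero, so $\langle u\rangle=0$. It follows that $|SD^{-1}\Pi F-u|_{\sigma'}\preceq\delta^2$. Apply $\Delta_X$ to the definition of $F$ and use $\mathrm iSJS=Q'\partial_\lambda$. We obtain
$$\big|\Delta_XF+Q'\partial_\lambda D^{-1}\Pi F-w_0-\mathsf b\big|_{\sigma',H^{-1}}\preceq\delta^2,\qquad\mathsf b=-E-\Delta_X(\dot\omega\cdot A). \tag{21}$$
Note that $\|\mathsf b\|_{\sigma,\rho,0}\preceq\delta$.

### Step 3. Recovering spatial regularity

On traveling functions of spatial mean zero, define
$$\mathcal My=\Delta y+(\Delta_X-\Delta)(y-\langle y\rangle)+Q'\partial_\lambda D^{-1}\Pi y .$$
For $y=F-\Delta^{-1}w_0$, the estimate (21) reads $|\mathcal My-\mathsf b|_{\sigma',H^{-1}}\preceq\delta^2$.

Let $\pi$ project onto spherical degrees $n\le1/\rho$, and let $\pi^\perp=1-\pi$. On traveling functions, $\partial_\lambda D^{-1}\Pi$ is the multiplier $pr(\ell)/(\omega\cdot\ell)$, which is bounded by $C\Gamma^{2\tau+1}$.

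Hence, on the range of $\pi^\perp$, the operator $\mathcal M_\perp=\pi^\perp\mathcal M\pi^\perp$ differs from $\Delta$ by $O(\varepsilon+\rho^2\Gamma^{2\tau+1})=O(\varepsilon)$. This holds both from $\|\cdot\|_{\sigma,\rho,2}$ to $\|\cdot\|_{\sigma,\rho,0}$ and from $|\cdot|_{\sigma',H^1}$ to $|\cdot|_{\sigma',H^{-1}}$. The same Neumann series inverts $\mathcal M_\perp$ in both settings. Put
$$\tilde y=\pi y+\mathcal M_\perp^{-1}\pi^\perp(\mathsf b-\mathcal M\pi y).$$

On the range of $\pi$, all these spatial norms are equivalent up to a fixed power of $\rho^{-1}$. Therefore $\|\tilde y\|_{\sigma,\rho,2}\preceq\delta$. Also
$$\tilde y-y=-\mathcal M_\perp^{-1}\pi^\perp(\mathcal My-\mathsf b),$$
so $|\mathcal M\tilde y-\mathsf b|_{\sigma',H^{-1}}\preceq\delta^2$. But $\mathcal M\tilde y-\mathsf b$ lies in the range of $\pi$. Hence $\|\mathcal M\tilde y-\mathsf b\|_{\sigma',\rho,0}\preceq\delta^2$.

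Set $h=D^{-1}\Pi\tilde y$ and $\dot Q=-\Delta\langle\tilde y\rangle$. Then $h$ is an odd traveling trigonometric polynomial in $\varphi$, of spatial mean zero, and
$$\|h\|_{\sigma,\rho,2}+\|\dot Q\|_{\sigma,\rho,0}+|\dot\omega|\preceq\delta .$$
The expression (6) equals $\mathcal M\tilde y-\mathsf b-\Delta_X(\tilde y-\langle\tilde y\rangle-\Pi\tilde y)$. It is therefore $\preceq\delta^2$ in $\|\cdot\|_{\sigma',\rho,0}$.

Replace each of $h,\dot Q,\dot\omega$ by its symmetrization $\frac12\big(f(a)+\overline{f(\bar a)}\big)$. This makes them real for real $a$. All the bounds persist, since (6) has real coefficients.

### Step 4. The new state

Update $(X,A)$ by (3), and add $\dot Q,\dot\omega$ to $Q,\omega$. Since $\rho_{k+1}\le\rho/8$, formulas (2) and (5) and Cauchy estimates show that the increments are $\preceq\delta$ in $\|\cdot\|_{\sigma,\rho_{k+1},2}$, and that $\|E^+\|_{\sigma',\rho_{k+1},0}\preceq\delta^2$.

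Next, $U^{-1}(D^+-\mathrm iB^+)U=D^+-\mathrm i(Z+\tilde R)$, where
$$\tilde R=R+U^{-1}(B^+-B)U+\mathrm iU^{-1}(\dot\omega\cdot\partial_\varphi U).$$
This operator is admissible. Since $U-I$ is $\mathfrak S$-valued, $|\tilde R|_{\sigma',\mathfrak S}\preceq\delta$.

By (19), the equation $DY-\mathrm i[Z,Y]=\Pi\tilde R$ has a unique solution with $Y=\Pi Y$ and $Y_\ell\mathcal H_m\subset\mathcal H_{m+pr(\ell)}$. It satisfies $|Y|_{\sigma',\mathfrak S}\preceq\delta$. By uniqueness it is a generator. Put
$$U^+=Ue^{\mathrm iY},\qquad Z^+=Z+\langle\tilde R\rangle .$$
The new remainder consists of the harmonics $|\ell|>\Gamma$ of $\tilde R$ and of terms at least quadratic in $(Y,\tilde R,\dot\omega)$. So $|R^+|_{\sigma_{k+1},\mathfrak S}\preceq\delta^2$.

Every operation was holomorphic on $\mathcal D_{k+1}$. By the choice of $M$, (I$_{k+1}$) and (II$_{k+1}$) hold. This completes the induction.

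## 6. The measure estimate

**Proposition 7.** The set $\mathcal O=\bigcap\mathcal O_k$ has relative measure $1-O(\varepsilon)$ in $\mathcal O_0$.

*Proof.* We use the coordinates $\xi_i=a_i^2$, which change relative measures by a bounded factor.

By (II) and Cauchy's estimate, the differences between $(\omega,Z)$ in state $k$ and in state 0 are Lipschitz in $a$ on $\mathcal O_k$. Their Lipschitz constant is at most $C\sum_{k'}\delta_{k'}^{3/4}/d_{k'+1}\le\varepsilon^3$. Hence, on $\mathcal O_k$ and for $m\ne0$,
$$\omega=\omega^0+\mathsf A\xi+\cdots,\qquad Z_m=Z_m^0+\sum_i\xi_iZ_{m,i}+\cdots, \tag{22}$$
where the omitted terms have Lipschitz constant $O(\varepsilon)$ in $\xi$.

**Eigenvalue branches.** A *branch* of $Z_m$ is one of its max–min or min–max eigenvalues, or the constant $0$. For $m=0$ the only branch is $0$. The values of the branches exhaust $\Sigma_m$. Each branch satisfies $\mu=\mu^0+O(\varepsilon^2)$, where $\mu^0$ is its value for $Z^0_m$, and $|\mu^0|\le2/p$.

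Let $m>0$, let $\xi,\xi'$ be points of $\mathcal O_k$ at Euclidean distance $d$, and fix $t>0$. By Lemma 6 and (22), for small $\varepsilon$,
$$\pm\big(Z_m(\xi')-Z_m(\xi)\big)\le d\Big(\frac{2t}p+\frac{C_*}tZ_m(\xi)\Big).$$
The min–max principle gives
$$|\mu(\xi')-\mu(\xi)|\le d\Big(\frac{3t}p+\frac{C_*}t|\mu^0|\Big). \tag{23}$$
For $m<0$, apply the same argument to $-Z_m$.

**One divisor.** Consider $\phi=\omega\cdot\ell+\mu-\mu'$, where $\mu,\mu'$ are branches of $Z_m$ and $Z_{m+pr(\ell)}$. By Lemmas 3 and 5, $\|\mathsf A^T\ell\|\ge c_*|\ell|/p$. Take $t=c_*/24$.

Choose $L>M$ and $\eta>0$, independently of $p$, so that
$$\frac{C_*}t\big(|\mu^0|+|\mu'^0|\big)\le\frac{c_*|\ell|}{4p}$$
whenever $|\ell|>L$ or $\max(|\mu^0|,|\mu'^0|)<\eta/p$. These are the values of $L$ and $\eta$ used in Lemma 4.

In these two cases, (22) and (23) give
$$|\phi(\xi)-\phi(\xi')|\ge\frac{c_*}{4p}\|\xi-\xi'\|\qquad\text{when }\xi-\xi'\text{ is parallel to }\mathsf A^T\ell. \tag{24}$$

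In the remaining case, Lemma 4(b) shows that $\omega^0\cdot\ell+\mu^0-\mu'^0\ne0$, because a trivial triple with $\ell\neq0$ involves a tangential mode. There are finitely many choices of $\ell$, of $m$ and of the larger frequency. The other frequency ranges over a compact set. So $|\phi|$ is bounded below independently of $\varepsilon$.

In all cases, by Fubini's theorem, for $\theta\le\varepsilon$,
$$\{\xi\in\mathcal O_k:|\phi|<\theta\}\ \text{ has relative measure at most }C\theta/\varepsilon^2\text{ in }\mathcal O_0. \tag{25}$$

**Counting.** Call a branch *$\theta$-large* if its modulus exceeds $\theta$ somewhere on $\mathcal O_k$. At any one point, at most $C\theta^{-3}$ branches exceed $\theta/2$ in modulus, since $Z$ is bounded in $\mathfrak S$. The branches are uniformly Lipschitz. Using a net of $C\theta^{-\nu}$ points, we see that at most $C\theta^{-\nu-3}$ branches are $\theta$-large.

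Fix $\ell$ with $\Gamma_{k-1}<|\ell|\le\Gamma_k$. Put
$$\theta_0=(\varepsilon/|\ell|)^{\nu+3},\qquad\theta_1=\theta_0^{\nu+4},\qquad\theta_2=\theta_1^{\nu+4}=(\varepsilon/|\ell|)^\tau .$$
Remove from $\mathcal O_k$ the sets where:

1. $|\omega\cdot\ell|<4\theta_0$;
2. $|\phi|<4\theta_1$, with one branch $\theta_0$-large and the other the constant $0$;
3. $|\phi|<2\theta_2$, with one branch $\theta_0$-large and the other $\theta_1$-large.

At every remaining point, (17) holds for this $\ell$. If neither branch is $\theta_0$-large, this follows from item 1. If one is $\theta_0$-large and the other is not $\theta_1$-large, it follows from item 2. Otherwise it follows from item 3.

By (25), the relative measure removed is at most
$$C\varepsilon^{-2}\big(\theta_0+\theta_0^{-\nu-3}\theta_1+\theta_0^{-\nu-3}\theta_1^{-\nu-3}\theta_2\big)=3C\varepsilon^{-2}\theta_0 .$$
Each $\ell\neq0$ is treated at exactly one step, and the sum over $\ell$ is $O(\varepsilon)$. ∎

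## 7. Proofs of the main results

**Proof of Theorem 1.** Fix $a\in\mathcal O$. By (II), for every integer $b$, the increments of $X,A,Q$ at step $k$ are at most $C_b\rho_{k+1}^{-b}\delta_k^{3/4}$ in $C^b(\mathbb T^\nu\times\mathbb S^2)$. This is summable for every $b$. For $b=s+1$ the sum is $O(\varepsilon^2)$, by the choice of $M$.

The limits are therefore smooth and real, and they satisfy (4) and $E=0$. Each $X(\varphi)$ preserves area and is $C^1$-close to the identity, so it is a diffeomorphism. Also $Q'=2+O(\varepsilon)$. By §2.2, $\psi=(\omega\cdot A)\circ X^{-1}$ solves (E$_1$), and (c) holds. Part (a) follows from (17) with $\mu=\mu'=0$ and its persistence at later steps.

In $C^{s+1}$ we have $X=x+O(\varepsilon)$ and $\omega\cdot A=Dh^{(1)}+O(\varepsilon^2)$. This gives the expansion in (b). The coefficients of $\psi(\varphi)$ on the harmonics $P_ie^{\mathrm ip\lambda}$ are $\frac12a_i\omega_ie^{\mathrm i\varphi_i}+O(\varepsilon^2)$ in $C^1(\mathbb T^\nu)$. So $\varphi\mapsto\psi(\varphi)$ is an embedding.

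For (d), let $w$ be the perturbation of $q$, composed with $X$. The linearized equation is $\partial_tw=Q'\partial_\lambda Gw$. A $p$-fold symmetric isovortical perturbation has the form $w=\{h,Q\}=\mathrm iSJu$ with $u\in\mathcal H$, and the equation becomes
$$\partial_tu=\mathrm iB(\varphi+\omega t)u .$$
In the limit, (16) holds with $R=0$. The blocks $Z_m$ with $m\ne0$ are self-adjoint, and $Z_0^2=0$ by Step 1. Hence $\|u(t)\|\le C(1+|t|)\|u(0)\|$. The norm $\|u\|$ is equivalent to $\||\partial_\lambda|^{-1/2}w\|_{L^2}$. ∎

**Proof of Corollary 2.** Choose $s$ so that the given neighborhood contains all smooth functions in a $C^s$ ball about $-cz$. Apply Theorem 1 with $\varepsilon$ small, and then (1) with $b=c+\Omega$.

Since $\psi$ is traveling, the torus $\varphi\mapsto b\psi(\varphi)-cz$ is invariant under (E$_\Omega$), with frequency vector $b\omega-pc\mathbf 1$. The estimate (24) for $\phi=\omega\cdot\ell$ passes to the limit. So for each $\ell\ne0$, every level set of $\omega\cdot\ell$ in $\mathcal O$ has measure zero. The components of $b\omega-pc\mathbf 1$ are therefore rationally independent for almost every $a\in\mathcal O$. ∎
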